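\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\def\RR{\mathbb{R}}
\def\eps{\varepsilon}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inr}{inr}
\DeclareMathOperator{\intr}{int}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Shadows and sharp regularity in partial transport]{Rectifiability of shadows and sharp global regularity in optimal partial transport}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study optimal partial transport with quadratic cost between two arbitrary bounded convex domains, which may overlap. For densities bounded away from zero and infinity, the optimal map is shown to be globally bi-H\"older. The free boundary is $C^{1,\alpha}$, up to the fixed boundary, near every point that the map does not fix; in particular, there is no singular set when the domains have disjoint closures. For continuous densities this holds for every $\alpha<1$, and the map is globally $W^{1,p}$ for every finite $p$. Examples show that $\alpha=1$ fails and that corners may occur at fixed points. We also prove that projecting a bounded convex domain onto a convex domain at positive distance always generates a shadow with rectifiable boundary.
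\end{abstract}

\maketitle

\section{Introduction}
In the optimal partial transport problem, a free boundary separates the mass which is used from the mass which is left behind. Indrei and Nurbekyan \cite{IN} estimated the size of the set where this free boundary might be singular by relating it to the shadow that one convex domain casts on another. In this paper we remove the smoothness and strict convexity assumptions from their theorem on shadows. Our main purpose, however, is to show that the exceptional set can be dispensed with altogether, and to determine the optimal H\"older regularity of the map and of the free boundary. Throughout, $n\ge2$ and domains are nonempty and open.

\subsection{Shadows of convex projections}
Let $P_\Lambda$ be the nearest point projection onto the closure of a convex domain $\Lambda$, and let $\Omega$ be a bounded convex domain with $\overline\Omega\cap\overline\Lambda=\emptyset$. We write $\partial P_\Lambda(\Omega)$ for the boundary of the shadow $P_\Lambda(\Omega)$ relative to $\partial\Lambda$. This set is known to be finitely $(n-2)$-rectifiable if $\partial\Lambda$ is $C^{1,1}$ and either $\Lambda$ is uniformly convex \cite[Proposition 4.1]{I} or $\Omega$ is strictly convex \cite[Theorem 3.1]{IN}. Both proofs place a cone outside the shadow at each boundary point. In \S\ref{sec:shadow} we do the same on a parallel surface of $\Lambda$ and obtain the following.

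\begin{itemize}
\item{[Theorem \ref{thm:shadow}]} The set $\partial P_\Lambda(\Omega)$ is finitely $(n-2)$-rectifiable, with no further assumption on either domain.
\end{itemize}

\subsection{The partial transport problem}\label{sec:intro2}
Let $\Omega,\Lambda\subset\RR^n$ be bounded convex domains, in any relative position. Let $f$ and $g$ be densities vanishing outside $\Omega$ and $\Lambda$ respectively, and suppose that for some $\theta>0$,
\begin{equation}\label{data}
\begin{gathered}
\theta\le f\le\theta^{-1}\ \text{ in }\Omega,\qquad \theta\le g\le\theta^{-1}\ \text{ in }\Lambda,\\
\|f\wedge g\|_{L^1}<m\le\min\{\|f\|_{L^1},\|g\|_{L^1}\}.
\end{gathered}
\end{equation}
The problem is to minimize $\int|x-y|^2\,d\gamma$ among nonnegative measures $\gamma$ of mass $m$ on $\RR^n\times\RR^n$ whose marginals are dominated by $f$ and $g$. (If $m\le\|f\wedge g\|_{L^1}$, no mass moves.) There is a unique minimizer $\gamma$ \cite{CM,F}. Denote its marginals by $f_m\le f$ and $g_m\le g$, and set
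\[
\Gamma:=\spt\gamma,\qquad X:=\spt f_m,\qquad Y:=\spt g_m .
\]
The sets $X$ and $Y$ are the closed \emph{active regions}, written $\overline{U_m\cap\Omega}$ and $\overline{V_m\cap\Lambda}$ in \cite{I,IN}. The \emph{free boundaries} are
\[
\mathcal F:=\overline{\Omega\cap\partial X},\qquad \mathcal F^*:=\overline{\Lambda\cap\partial Y}.
\]

For strictly convex domains separated by a hyperplane, Caffarelli and McCann \cite{CM} proved that $\Gamma$ is the graph of a homeomorphism $T:X\to Y$, and that the free boundaries are locally $C^{1,\alpha}$ outside a closed subset of the fixed boundary. This exceptional set has two sources: the active regions need not be convex, and they might have cusps at \emph{nontransverse} points, i.e.\ points $x\in\mathcal F$ with $(T(x)-x)\cdot(z-x)\le0$ for all $z\in\Omega$. For overlapping strictly convex domains, Figalli \cite{F} showed that $T$ is still a homeomorphism, and Indrei \cite{I} obtained $C^{1,\alpha}$ regularity away from the common region and an exceptional set. According to \cite[Theorem 4.3]{IN}, the exceptional set in $\mathcal F^*$ is $\mathcal H^{n-2}$ $\sigma$-finite when the domains are strictly convex with disjoint closures and $\partial\Lambda$ is $C^{1,1}$.

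Away from the fixed boundary, Chen and Liu \cite{CL} later removed the strict convexity, and Chen, Liu and X.-J.~Wang \cite{CLW1} proved $C^{2,\alpha}$ regularity for $C^2$ uniformly convex domains and H\"older densities. The work closest to ours is that of Chen, Liu and Xianduo Wang \cite{CLW2}. It treats domains with disjoint closures in the extreme case $m=\|g\|_{L^1}$, where $Y=\overline\Lambda$ is convex and there is only one free boundary. They rule out nontransverse points and prove global $C^{1,\alpha}$ regularity for strictly convex domains. For $C^2$ uniformly convex domains and continuous densities, they obtain $T\in W^{1,p}$ and $\mathcal F\in C^{1,1-\eps}$.

We allow every mass in \eqref{data}, every pair of bounded convex domains, and any overlap. The following results are proved in \S\ref{sec:reg}.

\begin{itemize}
\item{[Theorem \ref{thm:bounded}]} There is $\alpha=\alpha(n,\theta)>0$ such that $T\in C^{0,\alpha}(X)$ and $T^{-1}\in C^{0,\alpha}(Y)$. The free boundaries are $C^{1,\alpha}$, up to the fixed boundary, near every point not fixed by $T$, and no such point is nontransverse. If $\overline\Omega\cap\overline\Lambda=\emptyset$, there is therefore no exceptional set.

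\vskip .1in
\item{[Theorem \ref{thm:cont}]} If $f\in C(\overline\Omega)$ and $g\in C(\overline\Lambda)$, the same holds for every $\alpha<1$. Moreover, $T$ and $T^{-1}$ are globally $W^{1,p}$ for every $p<\infty$.

\vskip .1in
\item{[\S\ref{ex:corner}]} The free boundary may have a corner at a fixed point of $T$.

\vskip .1in
\item{[\S\ref{ex:log}]} The free boundary need not be $C^{1,1}$, even if the densities are constant and the domains have disjoint closures.
\end{itemize}

When $m=\|f\|_{L^1}=\|g\|_{L^1}$ the transport is complete. The first theorem then reduces to Caffarelli's \cite{C92}. The second reduces to a theorem of Chen, Li and Wang \cite{CLiW}, which followed results of Savin and Yu \cite{SY} and of Collins and Tong \cite{CT}.

The main difficulty is that neither $X$ nor $Y$ is convex. We work instead with sections of the potentials taken in $\overline\Omega$ and $\overline\Lambda$. These are convex, and we show that they carry transported mass comparable to their volume. This rests on a scale invariant, two-sided version of the volume comparison used in \cite[Theorem 1.1]{CLW2}. An elementary bound for the pairing between a section and its dual (Lemma \ref{lem:pairing}) then takes the place of centered sections, the localization lemma and Alexandrov's estimate. It requires no prior regularity and remains valid in the common region.

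For the sharp exponent we adapt the monotonicity formula of \cite{CT}. The idea of handling continuous densities by showing that only $o(N)$ of the first $N$ scales are bad is taken from \cite{CLiW}; we replace the blow-up analysis of that paper by an integration along rays. As there, the Sobolev bound comes from the interior estimate of \cite{C90} and a covering argument in the spirit of Savin \cite{S}.

\section{Rectifiability of shadows of arbitrary convex domains}\label{sec:shadow}

\begin{theorem}\label{thm:shadow}
Let $\Omega,\Lambda\subset\RR^n$ be convex domains with $\Omega$ bounded and $\overline\Omega\cap\overline\Lambda=\emptyset$. Then $\partial P_\Lambda(\Omega)$ is covered by finitely many Lipschitz images of bounded subsets of $\RR^{n-2}$. In particular, $\mathcal H^{n-2}(\partial P_\Lambda(\Omega))<\infty$.
\end{theorem}

\begin{proof}
Let $r:=\frac12\dist(\Omega,\Lambda)$ and $\Sigma:=\partial(\Lambda+B_r)$. The outer unit normal of the convex surface $\Sigma$ is $N(y)=(y-P_\Lambda y)/r$, which is Lipschitz. Let $E$ be the set of $y\in\Sigma$ for which the ray $\{y+tN(y):t\ge0\}$ meets $\Omega$. Then $E$ is bounded and open in $\Sigma$, and $P_\Lambda(E)=P_\Lambda(\Omega)$.

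Let $y\in\partial E$. Its ray misses $\Omega$ and meets $\overline\Omega$ at some $t>0$. A hyperplane separating the ray from $\Omega$ must therefore contain the ray. Hence there is a unit vector $\nu=\nu(y)\perp N(y)$ with $(x-y)\cdot\nu\le0$ for $x\in\overline\Omega$. Given $y'\in\overline E$, choose $t>0$ with $y'+tN(y')\in\overline\Omega$ and put
\[
a:=y'-y,\qquad b:=a+t\big(N(y')-N(y)\big).
\]
Then $b\cdot\nu\le0$, and $a\cdot b\ge|a|^2$ by convexity. Since $t$ is bounded, $|b|\le L|a|$ with $L\ge1$ independent of $y,y'$. Thus
\[
a\cdot\nu\le|a-L^{-2}b|\le\sqrt{1-L^{-2}}\,|a| .
\]
Split $\partial E$ into finitely many pieces, on each of which $(\nu,N)$ is within $\eta$ of a fixed orthonormal pair $(e,e')$. Let $y,y'$ lie in one piece. Applying the last inequality and $a\cdot N(y)\le0$ at both points, we get
\[
|a\cdot e|\le\big(\sqrt{1-L^{-2}}+\eta\big)|a|,\qquad|a\cdot e'|\le\eta|a| .
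\]
For small $\eta$, the orthogonal projection of each piece to $\{e,e'\}^\perp$ therefore has a Lipschitz inverse.

As $P_\Lambda$ is Lipschitz, it remains to show that $\partial P_\Lambda(\Omega)\subset P_\Lambda(\partial E)$. Let $z\in\partial P_\Lambda(\Omega)$. The fiber $\Sigma\cap P_\Lambda^{-1}(z)$ is a spherical section of the normal cone of $\Lambda$ at $z$. This cone is convex and contains no line, so the fiber is connected. Since $z$ is a limit of points of $P_\Lambda(E)$ and of points of $\partial\Lambda\setminus P_\Lambda(E)$, the fiber meets both closed sets $\overline E$ and $\Sigma\setminus E$. Hence it meets $\partial E$.
\end{proof}

\begin{remark}
The disjointness cannot be dropped; see \cite[Remark 3.3]{IN}.
\end{remark}

\section{Geometry of the sections in partial transport}\label{sec:sections}
From now on we assume \eqref{data}. Positive constants $c,C$ may depend on $\Omega,\Lambda,f,g,m$, but never on the base point or the height of a section, and $a\approx b$ means $cb\le a\le Cb$. An asterisk marks the counterpart of an object on the target side. All statements are symmetric in source and target. The inradius of a convex set is denoted by $\inr$.

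We start with the dual problem. The device of adding a point to each domain comes from \cite{CM}.

\begin{lemma}\label{lem:dual}
There are $\lambda>0$ and continuous $\phi,\phi^*:\RR^n\to[0,\lambda]$ such that:
\begin{itemize}
\item[(i)] $u:=\phi+\frac12|\cdot|^2$ and $\phi^*+\frac12|\cdot|^2$ are convex, and $\sqrt{2(\lambda-\phi)}$ and $\sqrt{2(\lambda-\phi^*)}$ are $1$-Lipschitz;
\item[(ii)] $G(x,y):=\phi(x)+\phi^*(y)+\frac12|x-y|^2-\lambda$ is nonnegative on $\overline\Omega\times\overline\Lambda$ and vanishes on $\Gamma$;
\item[(iii)] $f_m=f$ a.e.\ in $U:=\Omega\cap\{\phi>0\}$, and $g_m=g$ a.e.\ in $U^*:=\Lambda\cap\{\phi^*>0\}$.
\end{itemize}
\end{lemma}

\begin{proof}
Add an isolated point $o$ to $\overline\Omega$ and to $\overline\Lambda$, and extend the cost $\frac12|x-y|^2$ by zero. The measure
\[
\hat\gamma:=\gamma+(f-f_m)\otimes\delta_o+\delta_o\otimes(g-g_m)
\]
is optimal for its marginals, because every coupling of them gives mass at least $m$ to $\overline\Omega\times\overline\Lambda$. By Kantorovich duality \cite{V}, there are continuous $a,b$ such that $a(x)+b(y)$ is at most the cost, with equality on $\spt\hat\gamma$. Put $\lambda:=-a(o)-b(o)$, $\phi_0:=-a-b(o)$ and $\phi_0^*:=-b-a(o)$. These are nonnegative and satisfy (ii) and (iii). Define
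\begin{align*}
\phi(x)&:=\max_{y\in\overline\Lambda}\big(\lambda-\phi_0^*(y)-\tfrac12|x-y|^2\big)_+,\\
\phi^*(y)&:=\max_{x\in\overline\Omega}\big(\lambda-\phi(x)-\tfrac12|x-y|^2\big)_+ .
\end{align*}
These formulas give (i) and $G\ge0$. Since $\phi\le\phi_0$ on $\overline\Omega$ and $\phi^*\le\phi_0^*$ on $\overline\Lambda$, the rest of (ii) and (iii) persists. If $\lambda=0$, then $\Gamma$ lies on the diagonal and $m\le\|f\wedge g\|_{L^1}$, contrary to \eqref{data}.
\end{proof}

Note that $X$ and $Y$ are the projections of $\Gamma$, and that $\overline U\subset X$. Fix a \emph{base point} $(x_0,y_0)\in\Gamma$ and set
\[
w(x):=G(x,y_0),\qquad w^*(y):=G(x_0,y),\qquad\psi(x,y):=(x-x_0)\cdot(y-y_0).
\]
The function $w$ is convex, nonnegative on $\overline\Omega$, and zero at $x_0$. Since $w(x)+w^*(y)=\psi(x,y)+G(x,y)$,
\begin{equation}\label{young}
\psi\le w+w^*\ \text{ on }\overline\Omega\times\overline\Lambda,\qquad\psi=w+w^*\ \text{ on }\Gamma .
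\end{equation}
For $h>0$ define the sections and, following \cite{CT}, the extrinsic ball
\begin{gather*}
S_h:=\overline\Omega\cap\{w\le h\},\qquad S_h^*:=\overline\Lambda\cap\{w^*\le h\},\\
D_h:=\Gamma\cap\{\psi\le h\}\subset S_h\times S_h^* .
\end{gather*}
The sections are convex bodies, and
\begin{equation}\label{shrink}
x_0+t(S_h-x_0)\subset S_{th}\qquad(0<t\le1).
\end{equation}
If $(x,y)\in\Gamma$ and $x'\in\overline\Omega$, the inequality $G(x',y)\ge G(x,y)$ reads
\begin{equation}\label{subgrad}
w(x')\ge w(x)+(y-y_0)\cdot(x'-x).
\end{equation}
Consequently, for $0<t<1$,
\begin{equation}\label{inner}
(x,y)\in\Gamma,\quad x\in x_0+t(S_h-x_0)\quad\Longrightarrow\quad\psi(x,y)\le\frac{th}{1-t}.
\end{equation}

To compare the sections with the active region, put
\begin{gather*}
R:=\sqrt{2(\lambda-\phi^*(y_0))},\qquad R^*:=\sqrt{2(\lambda-\phi(x_0))},\qquad\rho:=\min\{R,R^*\},\\
q(x):=\tfrac12\big(R^2-|x-y_0|^2\big),\qquad q^*(y):=\tfrac12\big(R^{*2}-|y-x_0|^2\big).
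\end{gather*}
Then $w=\phi-q$. Hence $q(x_0)=\phi(x_0)\ge0$ and $q\ge-h$ on $S_h$. Also
\begin{equation}\label{radii}
|x_0-y_0|\le\rho\le\sqrt{2\lambda},\qquad R^2+R^{*2}=2\lambda+|x_0-y_0|^2\ge2\lambda .
\end{equation}
When the closures of the domains meet, $\rho$ may vanish. Since $\phi\ge q$ on $\Omega$, the convex set $K:=\Omega\cap\{q>0\}$ is contained in $U$; this is the interior ball property of \cite{CM}. If $x\in K$, then $K$ contains the segment $(x_0,x]$. Let
\[
K_h:=K\cap S_h,\qquad Q(h):=\max_{S_h}q .
\]
The function $Q$ is nonnegative and nondecreasing, and $Q(th)\ge tQ(h)$ for $t\le1$ by \eqref{shrink}. Contracting $S_h$ towards a maximum point of the concave function $q$, we see that if $Q(h)>0$, then
\begin{equation}\label{copy}
K_h\ \text{ contains a translate of }\ \frac{Q(h)}{Q(h)+h}\,\intr S_h .
\end{equation}
Finally, \eqref{inner} with $t=\frac12$ and Lemma \ref{lem:dual}(iii) give
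\begin{equation}\label{mass}
2^{-n}\theta\,|K_h|\le\gamma(D_h)\le\theta^{-1}|S_h| .
\end{equation}

The next lemma excludes cusps in a quantitative way.

\begin{lemma}\label{lem:cusp}
$Q(h)\ge ch$ for $0<h\le R^2$.
\end{lemma}

\begin{proof}
It suffices to bound $\delta:=Q(R^2)/R^2$ from below. We first claim that
\begin{equation}\label{cusp}
\int_{B_{rR}(y_0)}g_m\le Cr^{n+1}R^n\qquad\text{if }0<r\le\tfrac14\text{ and }r^2\ge\delta .
\end{equation}
On $S:=S_{16r^2R^2}$ we have $-16r^2R^2\le q\le r^2R^2$. For $x,x'\in S$ it follows that
\[
\tfrac18|x-x'|^2=q\big(\tfrac{x+x'}2\big)-\tfrac12q(x)-\tfrac12q(x')\le17r^2R^2 .
\]
So $\diam S\le12rR$, and $S$ lies in a spherical shell of radius comparable to $R$ and thickness at most $Cr^2R$. Hence $|S|\le Cr^{n+1}R^n$. Now let $(x,y)\in\Gamma$ with $|y-y_0|\le rR$. By \eqref{young}, $w(x)\le rR|x-x_0|$, and by convexity $w(x')\le rR|x'-x_0|$ for all $x'\in[x_0,x]$. Thus $w\le12r^2R^2$ on $S\cap[x_0,x]$, so the segment cannot leave $S$. Therefore $x\in S$, and \eqref{cusp} follows.

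Suppose that $R\le\sqrt\lambda/2$. By the Lipschitz bound in Lemma \ref{lem:dual}(i), $\phi^*>0$ in $B_R(y_0)$. The left side of \eqref{cusp} is then at least $c(rR)^n$. So every admissible $r$ satisfies $r\ge c$, which forces $\delta\ge c$.

The base points with $R\ge\sqrt\lambda/2$ form a compact set, on which $\max_{\overline\Omega}q$ is continuous. It is enough to show that this maximum is positive. Indeed, $S_h=\overline\Omega$ for $h\ge\max_{\overline\Omega\times\overline\Lambda}G$, so we then get $Q(C)\ge c$, and hence $Q(R^2)\ge c$.

Suppose then that $q\le0$ on $\overline\Omega$. We have $\delta=0$, so by \eqref{cusp} $g_m$ has density zero at $y_0$. If $K^*$ were nonempty, it would be an open convex subset of $U^*$ with $y_0$ in its closure, which is impossible. Hence also $q^*\le0$ on $\overline\Lambda$. It follows that $\phi(x_0)=\phi^*(y_0)=0$, that $|x_0-y_0|^2=2\lambda$, and that $x_0=P_\Omega(y_0)$ and $y_0=P_\Lambda(x_0)$. Therefore $|x-y|^2>2\lambda$ on $\Omega\times\Lambda$. But $\gamma$ is concentrated on $\Omega\times\Lambda$, and $|x-y|^2\le2\lambda$ on $\Gamma$. This is a contradiction.
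\end{proof}

\begin{lemma}\label{lem:volume}
For all $h>0$ we have $\gamma(D_h)\approx|S_h|\approx|S_h^*|$. If $h\ge\rho^2$, both sections have diameter at most $C\sqrt h$. If $\rho>0$, then $\inr K_{\rho^2}\ge c\rho$.
\end{lemma}

\begin{proof}
The sections are $\overline\Omega$ and $\overline\Lambda$ once $h\ge h_0:=2\lambda+\max_{\overline\Omega\times\overline\Lambda}G$, so we may assume $h\le h_0$. By symmetry let $\rho=R$; we prove the assertions on both sides. By \eqref{radii}, $R^{*2}\ge\lambda$, so Lemma \ref{lem:cusp} gives $Q^*(h)\ge ch$. By \eqref{copy} and \eqref{mass},
\[
|S_h^*|\approx\gamma(D_h)\le C|S_h| .
\]
If $h\le R^2$, the same argument gives $|S_h|\approx\gamma(D_h)$.

Let $R^2\le h\le h_0$. Since $q\ge-h$ on $S_h$, we have $\diam S_h\le2\sqrt{3h}$. On the other hand, for $|y-y_0|\le\sqrt h$,
\[
w^*(y)\le\phi(x_0)+\tfrac12|y-x_0|^2\le\tfrac12R^2+\tfrac12(R+\sqrt h)^2\le3h .
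\]
With \eqref{shrink} this gives $\inr S_h^*\ge c\sqrt h$. Thus
\[
ch^{n/2}\le|S_h^*|\le C|S_h|\le Ch^{n/2}.
\]
By convexity, both sections then have inradius and diameter comparable to $\sqrt h$. The last assertion follows from the case $h=\rho^2$, Lemma \ref{lem:cusp} and \eqref{copy}.
\end{proof}

By \eqref{young}, $\psi\le2h$ on $S_h\times S_h^*$. The key point is that a lower bound holds as well.

\begin{lemma}\label{lem:pairing}
There is $C_0\ge1$ such that for all $h>0$,
\begin{equation}\label{pairing}
|(x-x')\cdot(y-y')|\le C_0h\qquad\text{for }x,x'\in S_h,\ \ y,y'\in S_h^* .
\end{equation}
If $Q(h),Q^*(h)\ge h$, then \eqref{pairing} holds with $C_0=C_0(n,\theta)$. Moreover,
\begin{equation}\label{polar}
\inr S_h\cdot\diam S_h^*\le C_0h,\qquad\gamma(D_h)\le Ch^{n/2}.
\end{equation}
\end{lemma}

\begin{proof}
Contract each of $S_h$, $S_h^*$ by the factor $1-\eta$ about its barycenter. This removes at most the fraction $n\eta$ of its volume. By Lemma \ref{lem:volume}, for a fixed small $\eta$ there is $(x_1,y_1)\in D_h$ with $x_1$ and $y_1$ in the contracted sets. If $Q(h),Q^*(h)\ge h$, then by \eqref{copy} and \eqref{mass} we can take $\eta=\eta(n,\theta)$.

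A nonnegative affine function on a convex body is at most $n+1$ times its value at the barycenter. On $S_h$ it is therefore at most $C_1:=(n+1)/\eta$ times its value at $x_1$, and likewise on $S_h^*$. The function $2h-\psi$ is nonnegative on $S_h\times S_h^*$ and affine in each variable. Since $\psi\ge0$ on $\Gamma$,
\[
2h-\psi(x,y)\le C_1\big(2h-\psi(x_1,y)\big)\le C_1^2\big(2h-\psi(x_1,y_1)\big)\le2C_1^2h .
\]
So $|\psi|\le2C_1^2h$ on $S_h\times S_h^*$, and \eqref{pairing} follows by expanding the product.

The first part of \eqref{polar} is immediate from \eqref{pairing}. Applying \eqref{pairing} to the John ellipsoid of $S_h$ gives $|S_h||S_h^*|\le Ch^n$, which implies the second.
\end{proof}

We deduce that the two terms on the right of \eqref{young} are comparable. In the interior theory this is a known form of the engulfing property; see \cite{FM}.

\begin{lemma}\label{lem:sym}
There is $\kappa\in(0,\frac12)$, independent of the base point, such that
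\begin{equation}\label{sym}
\min\{w(x),w^*(y)\}\ge\kappa\,\psi(x,y)\qquad\text{for }(x,y)\in\Gamma .
\end{equation}
\end{lemma}

\begin{proof}
Let $H:=\psi(x,y)>0$ and suppose that $w(x)\le\eps^4H$. By symmetry it suffices to reach a contradiction for a fixed small $\eps$. Put $h:=\eps^2H$, so that $x\in S_h$ and $y\in S_H^*$. If $h\ge\rho^2$, Lemma \ref{lem:volume} gives $H\le C\sqrt h\sqrt H=C\eps H$, which is impossible.

If $h<\rho^2$, Lemma \ref{lem:cusp} provides $z\in S_h$ with $q(z)\ge ch$. Set
\[
x':=(1-\eps)x+\eps z\in S_h,\qquad x_1:=(1-\eps)x'+\eps x_0 .
\]
Since $q(x)\ge-\eps^2h$, concavity gives $q(x')\ge c\eps h-\eps^2h>0$, and so $q(x_1)>0$. Thus $x_1\in\overline U$, and there is $y_1$ with $(x_1,y_1)\in\Gamma$. By \eqref{inner},
\[
(x_0-x_1)\cdot(y_0-y_1)\le h/\eps=\eps H .
\]
In particular $y_1\in S_H^*$. Since $x-x_1=\eps(x-z)+\eps(x'-x_0)$, \eqref{pairing} at height $H$ yields
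\[
(x-x_1)\cdot(y-y_1)\le2C_0\eps H .
\]
So $(x_0,y_0)$ and $(x,y)$ both lie in the extrinsic ball of height $2C_0\eps H$ based at $(x_1,y_1)$. Applying \eqref{pairing} at that base point, we obtain $H\le2C_0^2\eps H$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:decay}
There is $\sigma=\sigma(n,\theta)\in(0,\frac12)$ such that if $\rho>0$ and $h=s\rho^2$ with $0<s\le1$, then
\begin{gather}
\inr K_h\ge c\rho s^{1-\sigma},\qquad\diam S_h^*\le C\rho s^\sigma,\label{decay}\\
Q(h)\ge cs^{-\sigma}h,\qquad|S_h\setminus K_h|\le Cs^\sigma|S_h| .\label{active}
\end{gather}
\end{lemma}

\begin{proof}
We first prove this with $\kappa$ in place of $\sigma$. Let $x\in K$, $x_t:=x_0+t(x-x_0)$ and $k(t):=w(x_t)$. For $0<t\le1$ there is $y_t$ with $(x_t,y_t)\in\Gamma$. By \eqref{subgrad}, \eqref{young} and \eqref{sym},
\[
tk'(t)=\psi(x_t,y_t)\ge\frac{k(t)}{1-\kappa}\qquad\text{for a.e. }t\in(0,1).
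\]
Hence $k(t)\le t^{1/(1-\kappa)}k(1)$, that is,
\begin{equation}\label{contract}
x_0+s^{1-\kappa}(K_{h'}-x_0)\subset K_{sh'}\qquad(h'>0,\ 0<s\le1).
\end{equation}
Take $h'=\rho^2$. Lemmas \ref{lem:volume} and \ref{lem:cusp} then give the first inequalities in \eqref{decay} and \eqref{active}. The second ones follow from \eqref{polar} and \eqref{copy}.

It remains to make the exponent depend only on $n$ and $\theta$. By the estimates just proved, there is $s_0\in(0,\frac14)$ such that, at every base point, the sections of height $h\le4s_0\rho^2$ have diameter at most $\rho/2$ and satisfy $Q(h),Q^*(h)\ge h$. Repeat the proof of Lemma \ref{lem:sym} for $H\le s_0\rho^2$. Only its second case occurs. Since $(x_1,y_1)\in S_H\times S_H^*$, Lemma \ref{lem:dual}(i) shows that the value of $\rho$ at $(x_1,y_1)$ is at least half its value at $(x_0,y_0)$. All heights used are at most $H$, so we may take $c=1$ and $C_0=C_0(n,\theta)$ throughout. Thus \eqref{sym} holds with a constant $\sigma(n,\theta)\in(0,\frac12)$ wherever $\psi\le s_0\rho^2$.

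By \eqref{sym}, this covers all points of $\Gamma$ lying over $K_{h'}$, where $h':=\kappa s_0\rho^2$. For this $h'$, \eqref{contract} therefore holds with $\sigma$ in place of $\kappa$. Since $h'\approx\rho^2$, we conclude as before.
\end{proof}

\section{Regularity of the optimal map and of the free boundary}\label{sec:reg}

\subsection{Bounded densities}

\begin{theorem}\label{thm:bounded}
Let $\Omega,\Lambda\subset\RR^n$ be bounded convex domains and assume \eqref{data}. There is $\alpha=\alpha(n,\theta)\in(0,1)$ with the following properties.
\begin{itemize}
\item[(i)] $\Gamma$ is the graph of a homeomorphism $T:X\to Y$ with $T\in C^{0,\alpha}(X)$ and $T^{-1}\in C^{0,\alpha}(Y)$.
\item[(ii)] There is $\Phi\in C^{1,\alpha}(\RR^n)$ with $\nabla\Phi(x)=T(x)-x$ on $X$ and $\Phi=0$ on $\mathcal F$ such that
\[
X=\overline\Omega\cap\{\Phi\ge0\},\qquad\Omega\cap\mathcal F=\Omega\cap\{\Phi=0\}
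\]
in a neighborhood of each $x_0\in\mathcal F$ with $T(x_0)\ne x_0$.
\item[(iii)] For each such $x_0$ there is $z\in\Omega$ with $(T(x_0)-x_0)\cdot(z-x_0)>0$, and $X$ is a Lipschitz epigraph near $x_0$.
\end{itemize}
The same holds for $\mathcal F^*$. In particular, if $\overline\Omega\cap\overline\Lambda=\emptyset$, both free boundaries are $C^{1,\alpha}$ hypersurfaces up to the fixed boundary, without exceptional points.
\end{theorem}

\begin{proof}
Let $(x_0,y_0),(x,y)\in\Gamma$. Then $y\in S_h^*$ for every $h>\psi=\psi(x,y)$, so Lemmas \ref{lem:volume} and \ref{lem:decay} give
\begin{equation}\label{ypsi}
|y-y_0|\le C\max\{\psi^{1/2},\ \rho^{1-2\sigma}\psi^\sigma\}.
\end{equation}
Since $\psi\le|x-x_0||y-y_0|$, we obtain, with $\alpha:=\sigma/(1-\sigma)$,
\begin{equation}\label{holder}
|y-y_0|\le C\max\{|x-x_0|,\ \rho^{1-\alpha}|x-x_0|^\alpha\}.
\end{equation}
Together with the symmetric estimate, this proves (i).

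For $x,x_0\in X$ we have
\[
\phi(x)-\phi(x_0)-(T(x_0)-x_0)\cdot(x-x_0)=w(x)-\tfrac12|x-x_0|^2,
\]
and $0\le w(x)\le\psi\le C|x-x_0|^{1+\alpha}$. Whitney's extension theorem gives $\Phi\in C^{1,\alpha}(\RR^n)$ with $\Phi=\phi$ and $\nabla\Phi=T-\mathrm{Id}$ on $X$. Since $U\subset\intr X$, we have $\Phi=0$ on $\mathcal F$.

Let $x_0\in\mathcal F$ and $y_0:=T(x_0)\ne x_0$. Then $R>0$ by \eqref{radii}, so by Lemma \ref{lem:cusp} there is $z\in K$. As $q(x_0)=\phi(x_0)=0$, concavity gives
\[
(y_0-x_0)\cdot(z-x_0)\ge q(z)>0 .
\]
Moving $z$ towards $x_0$, we may assume that $\nabla\Phi\cdot(z-x_0)>0$ on $[x_0,z]$. Then $\Phi$ increases strictly along $[x,z]$ for all $x$ near $x_0$.

Take such an $x$ in $\overline\Omega\cap\{\Phi\ge0\}$. The segment $(x,z]$ lies in $\Omega\cap\{\Phi>0\}$. Its intersection with $U$ contains $z$ and is relatively open. It is also relatively closed, because $\phi=\Phi$ on $\overline U$. Hence $(x,z]\subset U$ and $x\in X$. The reverse inclusion $X\subset\overline\Omega\cap\{\Phi\ge0\}$ is clear. Since $\nabla\Phi(x_0)\ne0$, (ii) follows. Finally, near $x_0$ both $\overline\Omega$ (if $x_0\in\partial\Omega$) and $\{\Phi\ge0\}$ are Lipschitz epigraphs in the direction $z-x_0$, which proves (iii).
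\end{proof}

\begin{remark}
In the setting of \cite[Theorem 4.3]{IN}, part (iii) shows that the sets called $\partial_{nt}\Lambda$, $A_1$ and $A_2$ there are empty. By part (ii), the free boundary is $C^{1,\alpha}$ at the remaining points of the exceptional set.
\end{remark}

\subsection{Continuous densities}
Assume now that $f\in C(\overline\Omega)$ and $g\in C(\overline\Lambda)$. On $\intr X$, the map $T$ is a continuous selection of the subdifferential of $u$, so $u$ is $C^1$ there and $\nabla u=T$. By Alexandrov's theorem, $T$ is differentiable a.e.\ in $\intr X$, with $DT$ symmetric and nonnegative.

Fix a base point with $\rho>0$ and write $\psi(x):=\psi(x,T(x))$. By \eqref{ypsi}, $\psi(x)>0$ for $x\ne x_0$. For a.e.\ $x\in K$ put
\[
A(x):=(x-x_0)\cdot DT(x)(x-x_0),\qquad e(x):=\Big(1-\frac{A(x)}{\psi(x)}\Big)_+\in[0,1].
\]
Note that $e=0$ if $w$ is homogeneous of degree two about $x_0$. Define
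\[
M(h):=\int\Big(1-\frac\psi h\Big)_+d\gamma,\qquad\mathcal E(h):=\frac1{hM(h)}\int_{K\cap\{\psi\le h\}}e^2\psi f\,dx .
\]
Since $\frac12\gamma(D_{h/2})\le M(h)\le\gamma(D_h)$, Lemma \ref{lem:volume} and \eqref{shrink} give
\begin{equation}\label{doubling}
M(h)\approx|S_h|\approx M(4h).
\end{equation}
The following is our version of the monotonicity formulas in \cite{CT,CLiW}.

\begin{lemma}\label{lem:mono}
As $N\to\infty$, $\sum_{j=1}^N\mathcal E(4^{-j}\rho^2)=o(N)$, uniformly in the base point.
\end{lemma}

\begin{proof}
Let $h=s\rho^2$ with $s\le1$. Along a ray from $x_0$ in $K$, with $r=|x-x_0|$, the function $\psi=r\partial_rw$ is continuous and nondecreasing. On almost every ray, $r\partial_r\psi=\psi+A$ a.e. If $0<r<b$ is the part of the ray in $K\cap\{\psi<h\}$, then
\[
\int_0^b(\psi+A)r^{n-1}dr\le\int_0^br^n\,d\psi\le n\int_0^b(h-\psi)r^{n-1}dr .
\]
We integrate over the directions and use $K\cap\{\psi\le h\}\subset S_h$ to get
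\begin{equation}\label{radial}
\int_{K\cap\{\psi\le h\}}(\psi+A)f\,dx\le n\,\frac{\max_{S_h}f}{\min_{S_h}f}\,hM(h).
\end{equation}
The same holds on the target side, with the same function $M$.

Both marginals of $\gamma$ are absolutely continuous. So for $\gamma$-a.e.\ $(x,y)\in K\times K^*$, the matrices $DT(x)$ and $D(T^{-1})(y)$ exist and are inverse to each other. The Cauchy--Schwarz inequality gives $AA^*\ge\psi^2$, and hence
\[
A+A^*-2\psi\ge\frac{(\psi-A)^2}{A}\ge e^2\psi .
\]
By \eqref{active}, the part of $D_h$ outside $K\times K^*$ has $\gamma$-measure at most $Cs^\sigma M(h)$. The function $M$ is locally Lipschitz, with $h^2M'(h)=\int_{D_h}\psi\,d\gamma$ for a.e.\ $h$. Therefore
\[
4h^2M'+hM\mathcal E\le\int_{D_h\cap(K\times K^*)}(2\psi+A+A^*)\,d\gamma+Cs^\sigma hM .
\]
Now apply \eqref{radial} and its counterpart. Both sections have diameter at most $Cs^\sigma$, and $f,g$ are uniformly continuous. We obtain
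\[
\frac{4hM'(h)}{M(h)}+\mathcal E(h)\le2n+\tau(s),
\]
where $\tau$ is bounded, independent of the base point, and tends to $0$ as $s\to0$. Integration gives
\[
\int_h^{\rho^2}\mathcal E(t)\frac{dt}t\le4\log\frac{h^{-n/2}M(h)}{\rho^{-n}M(\rho^2)}+\int_s^1\tau(t)\frac{dt}t\le C+\int_s^1\tau(t)\frac{dt}t ,
\]
where the last step uses \eqref{polar} and Lemma \ref{lem:volume}. By \eqref{doubling}, $\mathcal E(t)\le C\mathcal E(t')$ for $t\le t'\le4t$. Taking $s=4^{-N}$ proves the lemma.
\end{proof}

\begin{lemma}\label{lem:good}
For every $\eps\in(0,1)$ there is $\delta>0$, independent of the base point, such that if $h\le\kappa\rho^2$ and $\mathcal E(h/\kappa)\le\delta$, then
\[
\inr K_{h/4}\ge\frac{1-\eps}{2(1+\eps)}\,\inr K_h .
\]
\end{lemma}

\begin{proof}
For $x\in K_h$ let $x_t:=x_0+t(x-x_0)$, $k(t):=w(x_t)$ and
\[
I(x):=\int_0^1(e\psi)(x_t)\,\frac{dt}t .
\]
We have $tk'=\psi(x_t)$ and, for a.e.\ $x$, $t^2k''=A(x_t)$ for a.e.\ $t$. Since $k'$ is nondecreasing, the distributional derivative of $tk'-2k$ is at least
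\[
tk''-k'\ge-\frac{(e\psi)(x_t)}t .
\]
As $tk'-2k\to0$ when $t\to0$, it follows that $tk'-2k\ge-I(x)$, that is, $(k/t^2)'\ge-I(x)/t^3$. Integrating over $[\frac12,1]$,
\begin{equation}\label{half}
4w(x_{1/2})\le h+\tfrac32I(x)\qquad\text{for a.e. }x\in K_h .
\end{equation}

By \eqref{sym}, $\psi(x_t)\le th/\kappa$. By \eqref{doubling}, \eqref{copy} and Lemma \ref{lem:cusp}, $M(h/\kappa)\le C|K_h|$. The Cauchy--Schwarz inequality then gives $\int_{K_h}e\psi\le C\sqrt\delta\,h|K_h|$. The map $x\mapsto x_t$ sends $K_h$ into itself with Jacobian $t^n$, so
\[
\int_{K_h}I\,dx\le Ch|K_h|\int_0^1\min\{1,\sqrt\delta\,t^{-n-1}\}\,dt\le C\delta^{\frac1{2n+2}}h|K_h| .
\]
By \eqref{half}, the convex set $K':=\{x\in K_h:4w(x_{1/2})\le(1+\eps)h\}$ therefore satisfies
\[
|K_h\setminus K'|\le C\eps^{-1}\delta^{\frac1{2n+2}}|K_h| .
\]
For small $\delta$ this forces $K'$ to contain a translate of $(1-\eps)K_h$. Indeed, choose affine coordinates in which $B_1\subset K_h\subset\overline B_n$. If a point of $(1-\eps)K_h$ were outside $K'$, then $K_h\setminus K'$ would contain a half ball of radius $\eps$. Finally, by convexity $x_t\in K_{h/4}$ for $x\in K'$ and $t=\frac1{2(1+\eps)}$.
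\end{proof}

We shall also use Caffarelli's interior estimate \cite{C90} (see also \cite[Chapter 6]{G}), in its affine invariant form. For each $p<\infty$ there are $\eps_0,C>0$, depending only on $n$ and $p$, with the following property. Let $w$ be continuous and convex on a convex body $S$, with $\min w=0$ and $w=h$ on $\partial S$. If $|a\det D^2w-1|\le\eps_0$ in the Alexandrov sense for some constant $a>0$, then $w\in W^{2,p}(\{w<h/2\})$ and
\begin{equation}\label{caff}
\int_{\{w<h/2\}}|D^2w|^p\le C\Big(\frac h{(\inr S)^2}\Big)^p|S| .
\end{equation}

\begin{theorem}\label{thm:cont}
Let $\Omega,\Lambda\subset\RR^n$ be bounded convex domains, assume \eqref{data}, and let $f\in C(\overline\Omega)$, $g\in C(\overline\Lambda)$. Then Theorem \ref{thm:bounded} holds for every $\alpha\in(0,1)$. Moreover, $T\in W^{1,p}(\intr X)$ and $T^{-1}\in W^{1,p}(\intr Y)$ for every $p\in[1,\infty)$.
\end{theorem}

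\begin{proof}
\emph{Step 1: the exponent.} Fix $\eps\in(0,1)$, take $\delta$ from Lemma \ref{lem:good}, and let $h_j:=4^{-j}\kappa\rho^2$. By Lemma \ref{lem:mono}, $\mathcal E(h_j/\kappa)>\delta$ for at most $\eps N+C_\eps$ indices $1\le j\le N$. At these indices we use $\inr K_{h_{j+1}}\ge\frac14\inr K_{h_j}$, which follows from \eqref{shrink}. At the others we use Lemma \ref{lem:good}. Since $\inr K_{h_1}\ge c\rho$,
\[
\inr K_{h_{N+1}}\ge c_\eps\,\rho\,2^{-N}\Big(2^{-\eps}\,\frac{1-\eps}{1+\eps}\Big)^N .
\]
As $\eps$ is arbitrary, this and \eqref{polar} show that \eqref{decay} holds for every $\sigma<\frac12$, with constants depending on $\sigma$. Hence \eqref{holder}, and with it the whole proof of Theorem \ref{thm:bounded}, is valid for every $\alpha<1$.

\smallskip
\emph{Step 2: reduction to the set where $\rho>0$.} Write $\rho(x)$ for the value of $\rho$ at $(x,T(x))$, and let $O$ be the open set $\{x\in\intr X:\rho(x)>0\}$. If $x\in\intr X$ and $\phi(x)=0$, then $x$ minimizes $\phi$. So $T(x)=x$, $\phi^*(x)=\lambda$ and $\rho(x)=0$. Thus $O\subset U$. By invariance of domain $T(\intr X)=\intr Y$, so likewise $T(O)\subset U^*$. Since $T$ is a homeomorphism carrying $f_m$ to $g_m$,
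\[
\det D^2u=\frac f{g\circ T}\qquad\text{in }O
\]
in the Alexandrov sense, and the right side is uniformly continuous.

It suffices to prove that $T\in W^{1,p}(O)$. Indeed, by \eqref{radii} the continuous map $T-\mathrm{Id}$ vanishes on $\intr X\setminus O$. For $t>0$, the truncations $(\pm(T_i-x_i)-t)_+$ of its components vanish near that set. They are then bounded in $W^{1,p}(\intr X)$, and we let $t\to0$.

\smallskip
\emph{Step 3: the size of a neighborhood of $\partial O$.} By \eqref{holder} and Lemma \ref{lem:dual}(i), there is $c_1\in(0,1)$ such that $\frac12\rho(x_0)\le\rho(x)\le2\rho(x_0)$ whenever $x,x_0\in X$ and $|x-x_0|\le3c_1\rho(x_0)$. For $x\in O$ put
\[
d(x):=\min\Big\{c_1,\frac{\dist(x,\partial O)}{\rho(x)}\Big\}.
\]
We claim that
\begin{equation}\label{weight}
\int_Od^{-1/2}\,dx<\infty .
\end{equation}
Let $x_0\in O$, $\rho=\rho(x_0)$ and $E:=\partial O\cap B_{3c_1\rho}(x_0)$. Each $x_1\in E$ has $\rho(x_1)\approx\rho>0$, so $E\subset\partial X$. By Lemma \ref{lem:volume} at the base point $(x_1,T(x_1))$, $x_1$ is the vertex of an open cone of fixed aperture and height $c\rho$ which lies in $U$, and hence misses $E$. Split $E$ into at most $C$ pieces, of diameter less than this height, on each of which the axes of the cones are nearly parallel. Each piece lies on a Lipschitz graph with constant at most $C$. Hence $|E+B_{2t\rho}|\le Ct\rho^n$ for $t<c_1$.

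Every $x\in O\cap B_{c_1\rho}(x_0)$ with $d(x)<t$ belongs to $E+B_{2t\rho}$. By Besicovitch's theorem, $O$ is covered by balls $B_{c_1\rho(x_i)}(x_i)$ with bounded overlap, so that $\sum_i\rho(x_i)^n\le C$. Therefore $|\{d<t\}|\le Ct$, and \eqref{weight} follows.

\smallskip
\emph{Step 4: the covering.} Constants may now depend on $p$. Let $\eps:=\frac1{4(p+3n)}$ and let $\eta>0$ be small. For $x_0\in O$ write $\rho=\rho(x_0)$, $d=d(x_0)$, and set
\[
r:=\eta d^2\rho,\qquad\mu:=\rho/r .
\]
Then $B_r(x_0)\subset O$. By \eqref{young} and \eqref{holder} with $\alpha=1-\eps$, we have $w<h/2$ in $B_r(x_0)$, where $h:=Cr^2\mu^\eps$. For small $\eta$ we have $h\le\rho^2$, and \eqref{decay} with $\sigma=\frac12-\eps$ gives
\[
\diam S_h\le Cr\mu^{3\eps}\le Cr\mu^{1/2}=C\sqrt\eta\,d\rho .
\]
So we can fix $\eta$, independently of $x_0$, such that $S_h\subset O$ and \eqref{caff} applies to $w$ on $S_h$. It yields
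\[
\int_{B_r(x_0)}|D^2u|^p\le C\mu^{\eps(p+3n)}r^n\le Cd(x_0)^{-1/2}r^n\le C\int_{B_r(x_0)}d(x)^{-1/2}\,dx,
\]
since $d(x)\approx d(x_0)$ in $B_r(x_0)$. Besicovitch's theorem and \eqref{weight} now give $T\in W^{1,p}(O)$. The statement for $T^{-1}$ is symmetric.
\end{proof}

\subsection{Fixed points must be excluded in Theorem \ref{thm:bounded}}\label{ex:corner}
In both examples below, $f=\chi_\Omega$, $g=\chi_\Lambda$ and $m=|\Lambda|$. They are planar; products with a cube give examples in every dimension. We use the following criterion. Let $u$ be bounded and convex on $\Omega$, let $U:=\{u>\frac12|x|^2\}$, and suppose that $\nabla u$ carries $\chi_U$ to $\chi_\Lambda$. Then $(\mathrm{Id}\times\nabla u)_\#\chi_U$ is optimal. Indeed, with $v(y):=\sup_{x\in\Omega}(x\cdot y-u(x))$ we have
\[
\tfrac12|x-y|^2\ge-\big(u(x)-\tfrac12|x|^2\big)_+-\big(v(y)-\tfrac12|y|^2\big).
\]
Every competitor has second marginal $\chi_\Lambda$, so the integral of the left side is at least $-\int_\Omega(u-\frac12|x|^2)_+-\int_\Lambda(v-\frac12|y|^2)$. Our plan attains this value.

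Now take $\Omega:=(-1,1)\times(-3,3)$ and $u:=2(x_1)_+^2+\frac18x_2^2$. Then $U=\{|x_2|<2x_1<2\}$, and $\nabla u(x)=(4x_1,x_2/4)$ maps $U$ onto the triangle $\Lambda:=\{8|y_2|<y_1<4\}$, preserving area. The free boundary $\{|x_2|=2x_1\le2\}$ has a corner at the origin, which is the only fixed point of $T$.

\subsection{Theorem \ref{thm:cont} is sharp}\label{ex:log}
We construct convex domains with disjoint closures for which the free boundary is a curve
\begin{equation}\label{log}
x_2=-\big(\tfrac12+o(1)\big)\,x_1^2\log(1/x_1),\qquad x_1\downarrow0 .
\end{equation}
This curve is not $C^{1,1}$ at its endpoint. Since $T(x)-x$ is a nonvanishing normal to it, $T$ is not Lipschitz either.

The construction uses the partial Legendre transform. For small $\delta>0$, on the half disc $H:=\{z=t+is:t>0,\ |z|<\delta\}$ let
\[
W(z):=(z-iz^2)\log\frac1z,\qquad\mathbf x(z):=(t,\im W),\qquad\mathbf y(z):=(\re W,1+s).
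\]
Write $W'=a+ib$. Then $a>0$ on $\overline H\setminus\{0\}$, so $\mathbf x$ and $\mathbf y$ are injective on $\overline H$ and preserve orientation, and
\[
D\mathbf y\,(D\mathbf x)^{-1}=\frac1a\begin{pmatrix}a^2+b^2&-b\\-b&1\end{pmatrix}
\]
is positive definite with determinant one. As $\delta\to0$, the function $W(\delta z)/(\delta\log\frac1\delta)$ tends to $z$ in $C^2$ near the closed unit semicircle. So, up to affine maps, the images of the circular part of $\partial H$ under $\mathbf x$ and $\mathbf y$ are $C^2$-close to a semicircle, and have positive curvature. The diameter of $H$ is mapped by $\mathbf x$ into $\{x_1=0\}$. Hence $\Omega:=\mathbf x(H)$ is convex. On $\Omega$ we have $\mathbf y\circ\mathbf x^{-1}=\nabla u$ for the convex function $u$ given by
\[
u(\mathbf x(z))=(1+s)\im W+\re\Big[\Big(\frac{z^2}2-\frac{iz^3}3\Big)\log\frac1z+\frac{z^2}4-\frac{iz^3}9\Big],
\]
because the bracket is a primitive of $W$.

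Let $\Phi:=u-\frac12|x|^2$, and note that $\partial_{x_2}\Phi=1+s-\im W>0$. To find its zero set, put $s=\xi t^2$, $L:=\log(1/t)$ and $\omega:=(t,1/L,t^2L)$. Using $\log(1/z)=L-\log(1+i\xi t)$, one checks that
\[
\frac{\re W}{tL},\qquad\frac{\im W}{t^2L},\qquad\frac{\Phi}{t^2L}
\]
are given by real analytic functions of $(\xi,\omega)$ near $(\frac12,0)$, which at $\omega=0$ equal $1$, $\xi-1$ and $\xi-\frac12$ respectively. By the implicit function theorem, $\{\Phi=0\}$ is the curve $s=t^2\,\Xi(\omega)$, with $\Xi$ analytic and $\Xi(0)=\frac12$. This proves \eqref{log}.

Let $U:=\{\Phi>0\}$ and $\Lambda:=\nabla u(U)$. For small $\delta$, $\Omega$ is close to $(0,0)$ and $\Lambda$ is close to $(0,1)$. By the criterion of \S\ref{ex:corner}, it only remains to check that $\Lambda$ is convex. It is bounded by three arcs. The first comes from $|z|=\delta$ and was treated above. The second comes from $t=0$, $s\ge0$. It is the parabola $y_1=\frac\pi2(s+s^2)$, $y_2=1+s$, and $\Lambda$ lies to its right. The third is the image of $\{\Phi=0\}$, and $\Lambda$ lies above it. Since $(t\frac d{dt})^k\omega\to0$ as $t\to0$ for $k=0,1,2$, along this arc
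\[
y_1'=(1+o(1))L,\qquad y_1''=o(L/t),\qquad y_2'=O(t),\qquad y_2''=1+o(1).
\]
Hence $y_1'y_2''-y_2'y_1''=(1+o(1))L>0$, and the arc is the graph of a convex function. The interior angle of $\Lambda$ at $(0,1)$ is $\arctan(2/\pi)$. The other two corners are images of nearly right angles under local diffeomorphisms, so their angles are less than $\pi$. Thus $\Lambda$ is locally convex at each boundary point, and is therefore convex.

\begin{remark}
The domains in this example are piecewise smooth. We do not address whether $\mathcal F$ is $C^{1,1}$ up to the fixed boundary when both domains are smooth. That the map $T$ can fail to be Lipschitz was already shown in \cite{CLW2}.
\end{remark}

\end{document}
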